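\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\dt}{\partial_\tau}
\newcommand{\Dt}{\tfrac{d}{d\tau}}
\newcommand{\ls}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\mcf}{\textsc{mcf}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Sharp universality in MCF neckpinches]
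{Sharp universality in nondegenerate mean curvature flow neckpinches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider mean curvature flow near a nondegenerate singularity modeled on
$\bR^k\times\bS^m$, with no symmetry hypotheses. We prove that one symmetric
$k\times k$ matrix determines the flow in a full space-time neighborhood of the
singularity up to a power-law error, and we find the optimal power. In particular,
after a rigid motion and a unique dilation, the radii of any two nondegenerate
neckpinches in $\bR^3$ differ by $\cO(x^2+|t|)$. We also find the optimal rate of
rotational symmetrization, list all finite-order rates at which two such flows can
approach each other, and realize each rate by closed hypersurfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we determine how much a nondegenerate cylindrical singularity of mean
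curvature flow (\mcf) remembers of its initial data. In all dimensions and without
symmetry, we show that \textsc{(i)} the singularity carries a matrix-valued invariant,
\textsc{(ii)} this invariant determines the flow, up to and through the singular time,
modulo a power-law error, \textsc{(iii)} the flow becomes rotationally symmetric at a
power rate, \textsc{(iv)} two flows that do not agree to infinite order differ at a
rate taken from an explicit list, and \textsc{(v)} every invariant and every rate occurs.

Write points of $\bR^{n+1}=\bR^k\times\bR^{m+1}$, where $k,m\geq1$, as $X=(x,z)$, and put
the singularity at $X=0$, $t=0$. Near a cylinder, a solution $\cM_t$ is a radial graph
$|z|=u(x,\omega,t)$, with $\omega=z/|z|\in\bS^m$. Its rescaling
$\cN_\tau=e^{\tau/2}\cM_t$ is described by
\[
 \tau=-\log(-t),\qquad y=e^{\tau/2}x,\qquad v(y,\omega,\tau)=e^{\tau/2}u(x,\omega,t).
\]
Our starting point is the main result of \cite{GK}, which builds on \cite{GKS}.

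\begin{thmA}[Gang--Knopf]
Let $k=m=1$. A complete graph that starts sufficiently close to a standard neck
pinches at one point, along a unique axis. In suitably modulated rescaled coordinates,
its radius is $\sqrt{(2+by^2)/(1+b/2)}$, with $b=\{1+o(1)\}\tau^{-1}$, up to an error
$\cO(\tau^{-8/5}(1+y^2)^{3/2})$. Its angular derivatives are $\cO(\tau^{-33/20})$ for
bounded $y$.
\end{thmA}

Gang and Knopf conjectured that this extends to higher dimensions, and that generic
singularities of surfaces have universal asymptotic profiles. At leading order, much
more is now known. Cylindrical tangent flows are unique \cite{CM}, and one has the
following description \cite{SX,SWX}. (See \cite{AV,GW} for special cases.)

\begin{thmB}[Sun--Xue, Sun--Wang--Xue]
Let a unit-regular, cyclic mod $2$ Brakke flow have a multiplicity-one singularity modeled on
$\bR^k\times\bS^m$. After a rotation, there is $I\subseteq\{1,\dots,k\}$ such that
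$v^2=2m+m\tau^{-1}\sum_{i\in I}(y_i^2-2)+o(\tau^{-1})$ for bounded $y$. If the singularity
is \emph{nondegenerate}, meaning $I=\{1,\dots,k\}$, then it is isolated in space-time, and
$u^2(x,\omega,0)=\{1+o(1)\}\,m|x|^2/(2|\log|x||)$.
\end{thmB}

Choi, Daskalopoulos, and \v Se\v sum \cite{CDS} prove, for all $k$ and $m$, that a local
bending condition on the initial data produces a nondegenerate singularity. For such data,
they also obtain exponential decay in $\tau$ of angular derivatives. Nondegeneracy is
stable under perturbation \cite{SX2,CDS}. For closed surfaces, it is generic among
nonspherical singularities, by work of Sz\'ekelyhidi \cite{Sz1} at the first singular
time and of Daniels-Holgate, Hershkovits, and Sz\'ekelyhidi \cite{DHS} at all times.

These results identify the profile up to relative errors that are powers of
$1/\tau=1/|\log(-t)|$. The comparison with model flows in \cite{Sz2}
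(see \cite[\S2.1]{DHS}) likewise has error $\tau^{-19/10}$. For ancient flows,
Bamler and Lai \cite{BL1,BL2} obtain expansions to every order in $1/\tau$, parameterized by
a matrix, and use the difference of two flows to classify them. Part~\textsc{(i)} of our
theorem is a forward-in-time counterpart of their invariant. Exponential asymptotics have been
studied at degenerate cylindrical singularities \cite{SWX2} and at spherical ones
\cite{Se,HZ}, where there is no slowly decaying profile to hide them. To our knowledge,
Parts~\textsc{(ii)}, \textsc{(iv)}, and \textsc{(v)} below are new, even for surfaces, as are
the sharp rate and the fixed neighborhood in Part~\textsc{(iii)}.

The idea of passing beyond all logarithmic scales by subtracting two solutions is due to
Fermanian Kammerer and Zaag \cite{FZ}, for the semilinear heat equation. Nguyen and Zaag
\cite{NZ} realize the corresponding matrix for that equation. Our equation is
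quasilinear and is valid only where the flow is a graph. Moreover, the optimal exponent is set
by angular modes, which have no semilinear analogue.

\medskip

The paper is organized in this way. Section~\ref{Prelim} contains notation, assumptions, and an outline,
and Section~\ref{Evolve} contains the evolution equations. Section~\ref{First} controls the
graphical region. Sections~\ref{Inner} and \ref{Outer} estimate differences of solutions, first
for bounded $y$ and then in a fixed neighborhood. Section~\ref{Second} constructs examples, and
Section~\ref{Finish} assembles the proof. Two technical lemmas are proved in appendices.

To state the result, let $\cH_{j,l}$ be the span of the products of a Hermite polynomial of
total degree $j$ on $\bR^k$, for the weight $e^{-|y|^2/4}$, with a spherical harmonic of
degree $l$ on $\bS^m$. Set
\[
 \mu_{j,l}=1-\frac j2-\frac{l(l+m-1)}{2m},\qquad
 \beta_{j,l}=j\Big(\frac{l(l+m-1)}{m}-1\Big),\qquad
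 \gamma=\min\Big\{\frac12,\frac1m\Big\}.
\]
Let $E(\mu,\beta)$ be the sum of the $\cH_{j,l}$ with $(\mu_{j,l},\beta_{j,l})=(\mu,\beta)$.
Then $E(-\gamma,0)$ equals $\cH_{2,1}$ if $m=1$, $\cH_{2,1}\oplus\cH_{0,2}$ if $m=2$, and
$\cH_{0,2}$ if $m\geq3$. We call $(\mu,\beta,\psi)$ \emph{admissible} if
$0\neq\psi\in E(\mu,\beta)$ and either $\mu<0$ or $(\mu,\beta)=(0,-2)$. A bar denotes the
average over $\bS^m$. Expansions in $\tau$ hold in $C^j$, for every $j$, on bounded sets of $y$.

\begin{main}
Let $\cM$ and $\tilde\cM$ be solutions of \mcf\ with nondegenerate singularities modeled on
$\bR^k\times\bS^m$, in the sense of Assumptions~[A1]--[A3] of Section~\ref{Assume}.

\textsc{(i)} There is a unique symmetric $k\times k$ matrix $\Lambda=\Lambda(\cM)$ such that
\begin{multline*}
 v^2=2m+m\Big(\frac1\tau+(4+k-m)\frac{\log\tau}{\tau^2}\Big)(|y|^2-2k)\\
 +\frac m{\tau^2}\big(2k+\Lambda(y,y)-2\tr\Lambda\big)+\cO(\tau^{-5/2}).
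\end{multline*}
The parabolic dilation $\lambda\cM_{t/\lambda^2}$ has invariant $\Lambda-(2\log\lambda)\mathrm{Id}$.

\textsc{(ii)} One has $\Lambda(\cM)=\Lambda(\tilde\cM)$ if and only if, for some $\delta>0$,
\begin{equation}\label{universal}
 |\tilde u-u|\ls(|x|^2+|t|)^{\frac12+\gamma}\qquad(|x|\leq\delta,\ -\delta\leq t<0).
\end{equation}
If $k=1$, exactly one dilation of $\tilde\cM$ has this property. If \eqref{universal} holds
and both flows continue past $t=0$ as in [A4], then for all small $X$ and all small $t,t'$ of
either sign,
\begin{equation}\label{arrival}
 X\in\cM_t\cap\tilde\cM_{t'}\quad\Longrightarrow\quad|t-t'|\ls|X|^{2+2\gamma}.
\end{equation}

\textsc{(iii)} There is $\psi_\cM\in E(-\gamma,0)$ such that
$v-\bar v=e^{-\gamma\tau}\{\psi_\cM+\cO(\tau^{-4/5})\}$. For some $\delta>0$ and all $i,j\geq0$,
\begin{equation}\label{round}
 u^i\,|\nabla_x^i\nabla_\omega^j(u-\bar u)|\ls(|x|^2+|t|)^{\frac12+\gamma}
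 \qquad(|x|\leq\delta,\ -\delta\leq t<0).
\end{equation}

\textsc{(iv)} Either $\tilde v-v=\cO(e^{-N\tau})$ for every $N$, or there is an admissible
$(\mu,\beta,\psi)$ such that
\begin{equation}\label{rates}
 \tilde v-v=\tau^\beta e^{\mu\tau}\{\psi+o(1)\}.
\end{equation}

\textsc{(v)} Every pair consisting of a symmetric matrix and an element of $E(-\gamma,0)$
equals $(\Lambda(\cM),\psi_\cM)$ for some flow $\cM$ of closed embedded hypersurfaces whose only
singular point at $t=0$ is the origin. Given any such $\cM$ and any admissible
$(\mu,\beta,\psi)$, another such flow $\tilde\cM$ satisfies \eqref{rates}. In particular,
the exponents in \eqref{universal}--\eqref{round} are optimal for all $k$ and $m$.
\end{main}

For the neckpinches of Theorem~A, Part~\textsc{(iii)} replaces the logarithmic rate
$\tau^{-33/20}$ by the rate $e^{-\tau/2}=\sqrt{-t}$. Combining Part~\textsc{(ii)} with
Theorem~B and \cite{DHS} gives a strong form of the universality predicted in \cite{GK}:
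\emph{after a rigid motion and a dilation, any two nonspherical singularities of generic
flows of closed surfaces in $\bR^3$ have arrival times that agree up to $\cO(|X|^3)$.}
We do not treat degenerate singularities. Nor do we decide whether the first alternative in
\textsc{(iv)} forces two closed flows to coincide.

\section{Preliminaries}\label{Prelim}

\subsection{Notation}
We write $\rho=\sqrt{2m}$, $\jy=\sqrt{1+|y|^2}$, and
\[
 h=|y|^2-2k,\qquad U(y,\tau)=2m+m|y|^2/\tau .
\]
Undecorated derivatives $\nabla^j$ refer to the product metric of $\bR^k\times\bS^m$.
The relation $\ls$ means inequality up to a constant, which may depend on the flows. The
norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of
$L^2(e^{-|y|^2/4}dy\,d\omega)$. We use the standard facts that the corresponding space $H^1$
embeds compactly in $L^2$ and that $\|\jy f\|\ls\|f\|_{H^1}$.

Let $Q_r$ be the product of the closed balls of radius $r$ about the origin in $\bR^k$ and
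$\bR^{m+1}$. A hypersurface is \emph{a graph in $Q_r$} if its entire intersection with $Q_r$ is
a radial graph over the first ball. Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on
$[0,\frac12]$ and is supported in $[0,1)$. Given $K\geq1$, set $\chi=\chi_0(|y|/(K\sqrt\tau))$.

\begin{definition}
A positive function $v$ is \emph{$(K,\eta)$-tame}, with constants $C_j$, if for
$|y|\leq2K\sqrt\tau$,
\[
 |v^2-U|\leq1,\qquad|\nabla v|+|\nabla^2v|\leq\eta,\qquad
 |\nabla^j(v-\rho)|\leq C_j\jy^2/\tau\quad(j\geq0).
\]
\end{definition}

\subsection{Main Assumptions}\label{Assume}
Our hypotheses are local.
\begin{itemize}
\item[{[A1]}] For small $t<0$, $\cM_t$ is a smooth solution of \mcf, properly embedded in a fixed
ball about the origin.
\item[{[A2]}] As $\tau\to\infty$, $\cN_\tau\to\{|z|=\rho\}$ locally smoothly with multiplicity one.
\item[{[A3]}] One has $v^2=2m+mh/\tau+o(1/\tau)$, uniformly for bounded $y$.
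\end{itemize}
Only for \eqref{arrival} do we use:
\begin{itemize}
\item[{[A4]}] The flow extends to small $t\geq0$. Its space-time track is closed, and it is a
smooth properly embedded flow near every point other than $(0,0)$.
\end{itemize}
After a translation and a rotation, all four hold at the nondegenerate singularities of Theorem~B.
The flows of Theorem~A satisfy [A1]--[A3] in their limiting coordinates. Indeed, by
\cite[Theorem~5 and Corollary~1]{GK}, their scale $\lambda$ obeys
$-\lambda\lambda_t=\frac12-\frac b4+\cO(b^2)$. So $\lambda^2=|t|\{1-\frac b2+o(b)\}$, whence
$v^2=2+b(y^2-2)+o(b)$.

\subsection{Strategy of the proof}
The linearization of the rescaled flow at the cylinder,
\[
 L=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2m}\Delta_\omega+1,
\]
acts on $\cH_{j,l}$ by $\mu_{j,l}$. Its eigenvalues lie in $2\kappa\mathbb Z$, where
$\kappa=1/(4m)$. The neck adds a term of size $1/\tau$, which turns the rate
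$e^{\mu_{j,l}\tau}$ into $\tau^{\beta_{j,l}}e^{\mu_{j,l}\tau}$. The positive eigenvalues
correspond to translations of space-time. The other modes that matter most are these:
\[
\begin{tabular}{ccc}
\emph{Space}&\emph{Rate}&\emph{Effect}\\
$\cH_{1,1}$&$1$&tilts the axis (excluded by [A2])\\
$\cH_{2,0}$&$\tau^{-2}$&changes $\Lambda$\\
$\cH_{2,1}$&$e^{-\tau/2}$&bends the axis\\
$\cH_{3,0}$&$\tau^{-3}e^{-\tau/2}$&skews the neck\\
$\cH_{0,2}$&$e^{-\tau/m}$&makes cross sections elliptical
\end{tabular}
\]
A cutoff at $|y|\sim K\sqrt\tau$ costs only $e^{-K^2\tau/40}$ in the Gaussian norm. Since $K$ is
arbitrary, every exponential rate can be seen in the difference of two solutions. One explicit
barrier then carries the estimate to a fixed neighborhood, with no logarithmic loss. The same
mode inequalities, used in a shooting argument, produce the examples.

\section{How solutions and their differences evolve}\label{Evolve}

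Let $Du=(\nabla_xu,u^{-1}\nabla_\omega u)$, and let $D^2u$ be the symmetric form with blocks
$\nabla_x^2u$, $u^{-1}\nabla_x\nabla_\omega u$, and $u^{-2}\nabla_\omega^2u$. A radial graph moves
by \mcf\ exactly when
\begin{equation}\label{u-eq}
 \partial_tu=F(u):=\Delta_xu+\frac{\Delta_\omega u}{u^2}-\frac mu
 -\frac{D^2u(Du,Du)+u^{-3}|\nabla_\omega u|^2}{1+|Du|^2}.
\end{equation}
Equivalently, $\dt v=F(v)-\frac12y\cdot\nabla_yv+\frac12v$. If $v$ is independent of $\omega$, this says that
$V=v^2$ solves
\begin{equation}\label{V-eq}
 \dt V+\tfrac12y\cdot\nabla V-V+2m=\Delta V-\frac{|\nabla V|^2}{2V}
 -\frac{2v\,\nabla^2v(\nabla v,\nabla v)}{1+|\nabla v|^2}.
\end{equation}
Appendix~\ref{AppFormal} constructs the following approximate solution.

\begin{lemma}\label{Formal}
Let $b=\tau^{-1}+(4+k-m)\tau^{-2}\log\tau$. There is a quadratic polynomial $f_3$ in $|y|^2$ such that
\[
 v_*:=\rho\big(1+\tfrac12bh+kb^2+b^3f_3\big)^{1/2}
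\]
has these properties for all $K,\eta$ and large $\tau$. It is $(K,\eta)$-tame, and the residual
$\cR=F(v_*)-\frac12y\cdot\nabla v_*+\frac12v_*-\dt v_*$ satisfies
$|\nabla^j\cR|\ls\tau^{-19/5}\jy^{N_j}$ on $|y|\leq2K\sqrt\tau$, for some exponents $N_j$.
\end{lemma}

We study three kinds of difference $w$:
\begin{itemize}
\item[{[D1]}] $w=\tilde v-v$, where $v$ and $\tilde v$ are solutions;
\item[{[D2]}] $w=\Omega v$, where $v=\tilde v$ is a solution and $\Omega$ is a Killing field of $\bS^m$;
\item[{[D3]}] $w=\tilde v-v$, where $\tilde v$ is a solution and $v=v_*$.
\end{itemize}
Each satisfies the linear equation
\begin{equation}\label{w-eq}
 \dt w=\cL w,\qquad \cL=\cP-\tfrac12y\cdot\nabla_y+\tfrac12,\qquad
 \cP=\int_0^1F'\big(v+\sigma(\tilde v-v)\big)\,d\sigma,
\end{equation}
except that in case [D3], $\cR$ is added to the right-hand side.

We use two standard local facts. The first follows from the interior gradient and curvature
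estimates of Ecker and Huisken \cite{EH}; compare \cite[Theorem~1.5]{INS}.

\begin{lemma}\label{Pseudo}
There is $D_0=D_0(n)$ with the following property. Call a hypersurface \emph{flat at $X$} if its
intersection with $B_{D_0}(X)$, possibly empty, lies in the graph of a $D_0^{-1}$-Lipschitz
function over a hyperplane. Let $\cM_t$, $0\leq t<T\leq1$, be a smooth flow, properly embedded in
$B_{D_0}(X)$, with $\cM_0$ flat at $X$. Then $\cM_t\cap B_1(X)$ lies in a $1$-Lipschitz graph, and its
second fundamental form satisfies $|\nabla^jA|\leq C(j,n)t^{-(j+1)/2}$.
\end{lemma}

\begin{lemma}\label{Persist}
Let $\cM^i_t$, $0\leq t<T_i$, be smooth flows, properly embedded in balls that exhaust $\bR^{n+1}$.
Suppose $\cM^i_0\to\{|z|=r_0\}$ in $C^3_{\rm loc}$ with multiplicity one, and let $T<r_0^2/(2m)$.
Then on compact sets, the $C^2$ distance from $\cM^i_t$ to $\{|z|^2=r_0^2-2mt\}$ tends to zero,
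uniformly for $t\in[0,T]\cap[0,T_i)$. The same holds in each $C^j$ for $t$ bounded away from zero.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{Pseudo} at a small scale depending only on $n$ and $r_0^2-2mT$. With Schauder
estimates, it represents the flows for a definite time by single local graphs. These are bounded in
$C^{2,\alpha}$ up to $t=0$, and in every $C^j$ for positive times. Any subsequential limit is a
complete flow of bounded curvature starting from the cylinder. Such flows are unique \cite{CY}, so
the limit is the shrinking cylinder. Finitely many repetitions reach time $T$.
\end{proof}

\section{The first bootstrap machine}\label{First}

This machine alternates extension and improvement, in the manner of \cite{CIM,CM}. Its two corollaries
are essentially known \cite{SX,SWX}. We give proofs because Section~\ref{Second} needs a version that
is uniform on finite time intervals.

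\subsection{Inputs}
Let $\cN_\tau$, $\tau_0\leq\tau<\tau_1\leq\infty$, be a smooth rescaled flow, properly embedded in
the ball of radius $\tau$. Let $r(\tau)$ be continuous and piecewise smooth, with $R\leq r\leq K\sqrt\tau$ and
$0\leq r'\leq r/12$. We assume:
\begin{itemize}
\item[{[C0]}] $\cN_{\tau_0}$ is a graph in $Q_{2r(\tau_0)}$, with
$|v^2-U|\leq\ve\max\{R^2,|y|^2\}/\tau_0$ and $\sum_{j=1}^3|\nabla^jv|\leq\ve$.
\item[{[C1]}] For all $\tau\in[\tau_0,\tau_1)$, $\big||z|^2-U\big|\leq\ve R^2/\tau$ at all points
$(y,z)\in\cN_\tau\cap Q_R$.
\end{itemize}

\subsection{Outputs}
\begin{theorem}\label{Radius}
Given $K\geq1$ and $\eta\in(0,1)$, there are $\ve,R,\tau_*$, with $\ve R^2\geq4mk$, such that the following
holds. If $\tau_0\geq\tau_*$ and [C0]--[C1] hold, then for $\tau\in[\tau_0,\tau_1)$, $\cN_\tau$ is a graph in
$Q_{r(\tau)}$, with
\[
 |\nabla v|+|\nabla^2v|\leq\eta,\qquad|v^2-U|\leq\eta\,\frac{R^2+|y|^2}{2r^2}.
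\]
\end{theorem}

\begin{corollary}\label{Tame}
Assume [A1]--[A3]. For all $K,\eta$ and large $\tau$, $\cN_\tau$ is a graph in $Q_{2K\sqrt\tau}$ and
$v$ is $(K,\eta)$-tame. Uniformly in that region,
\begin{equation}\label{profile}
 v^2=U-2mk/\tau+o(\jy^2/\tau),\qquad\nabla^jv=o(1)\quad(j\geq1).
\end{equation}
\end{corollary}

For small $s>0$, let $t_s$ be the small negative time with $s^2=|t_s|\,|\log|t_s||$. Then
$|t_s|=\{1+o(1)\}s^2/(2|\log s|)$.

\begin{corollary}\label{Global}
Assume [A1]--[A3]. For some $\delta>0$ and all small $t<0$, $\cM_t$ is a graph in $Q_\delta$.
As $(x,t)\to(0,0)$,
\begin{equation}\label{global}
 u^2=\{1+o(1)\}\,m\Big(\frac{|x|^2}{|\log(|x|^2+|t|)|}-2t\Big),\qquad|Du|+u|D^2u|=o(1).
\end{equation}
Under [A4], if $s$ is small and $0\leq t\leq|t_s|/4$, then $\cM_t\cap\partial Q_s$ is a radial graph over
$\{|x|=s\}$, and \eqref{global} holds there too.
\end{corollary}

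\subsection{Structure}
\begin{proof}[Proof of Theorem~\ref{Radius}]
All times below are understood to be less than $\tau_1$. Call a graph \emph{fine} if
$|v^2-U|+\sum_{j=1}^3|\nabla^jv|\leq\delta$, and \emph{coarse} if $|v^2-U|\leq1$ and
$|\nabla v|+|\nabla^2v|\leq\eta$.

\textsc{Extension.} There are $\delta,L_0,C$, depending only on $n,K,\eta$, with the following property.
Let $\tau'$ be large, let $2L_0\leq s\leq2K\sqrt{\tau'}$, and let $\cN_{\tau'}$ be fine in $Q_s$.
Then for $\tau'\leq\tau\leq\tau'+2$, $\cN_\tau$ is coarse in the box of size
$e^{(\tau-\tau')/2}(s-L_0)$. Moreover, $\|v\|_{C^4}\leq C$ there if $\tau\geq\tau'+1$.

Indeed, near $(y_0,0)$, the hypersurface $\cN_{\tau'}$ is close to the cylinder $|z|^2=U(y_0,\tau')$, whose
radius lies in a fixed compact subset of $[\rho,\infty)$. The rescaled flow takes that cylinder to
\[
 |z|^2=2m+e^{\tau-\tau'}m|y_0|^2/\tau'=U(e^{(\tau-\tau')/2}y_0,\tau)+\cO(K^2/\tau).
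\]
So Lemma~\ref{Persist} gives the claim at bounded distance from the axis. Shrinking spheres keep the
rest of the box empty.

\textsc{Improvement.} Suppose the flow is coarse in $Q_{5r/4}$ on an interval starting at $\tau_0$.
For $R\leq|y|\leq5r/4$ and $p\geq12$, define
\[
 V_\pm=U\pm\Big(\frac{2\ve|y|^2-A}\tau+Z\Big),\qquad Z=\Big(\frac{4|y|}{5r}\Big)^p.
\]
We will have $\ve\leq\frac12$ and $\ve R^2\geq A$, so $V_\pm\geq1$. The right side of \eqref{V-eq}, evaluated at $V_\pm$,
is then at most
\[
 C(|\nabla^2V_\pm|+|\nabla V_\pm|^2)\leq C_K/\tau+Cp^2Z/R^2
\]
in absolute value. The left side, multiplied by $\pm1$, is at least
\[
 \frac{A-C_K}\tau+\Big(\frac p2-1-p\frac{r'}r\Big)Z\geq\frac{A-C_K}\tau+\frac p3Z.
\]
Take $A=2C_K$, and take $R$ large in terms of $p$ and $\ve$. Then $\sqrt{V_+}$ is a supersolution and
$\sqrt{V_-}$ a subsolution of the equation for $v$. We have $V_-\leq v^2\leq V_+$ at time $\tau_0$ by [C0], at
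$|y|=R$ by [C1], and at $|y|=5r/4$ because $Z=1$ there. The comparison principle and [C1] give
\begin{equation}\label{improved}
 |v^2-U|\leq\ve_1(R^2+|y|^2)/r^2\leq2\ve_1\quad(|y|\leq r),\qquad\ve_1:=2\ve K^2+(4/5)^p.
\end{equation}

\textsc{Induction.} Choose $\ve$ and $p$ so that $\ve_1$ is small in terms of $\delta,C,\eta$. Then choose
$R\geq6L_0$ large, and finally $\tau_*$. By [C0] and extension, the flow is coarse in $Q_{5r/4}$ on
$[\tau_0,\tau_0+2]$. Suppose this is known on $[\tau_0,\tau_0+i+1]$ for some $i\geq1$, along with the
$C^4$ bound from time $\tau_0+1$ on. Derivatives of $\sqrt U$ are $\cO(\tau^{-1/2})$. So interpolation between
\eqref{improved} and the $C^4$ bound shows that $\cN_{\tau_0+i}$ is fine in $Q_r$. Since $r'\leq r/12$ and
$\frac56e^{5/12}>\frac54$, extension gives coarseness in $Q_{5r/4}$, and the $C^4$ bound, on
$[\tau_0+i+1,\tau_0+i+2]$. Hence coarseness and \eqref{improved} hold at all times.
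\end{proof}

\begin{proof}[Proof of Corollary~\ref{Tame}]
Apply Theorem~\ref{Radius} with $3K$ in place of $K$ and with
$r=\min\{Re^{(\tau-\tau_0)/12},3K\sqrt\tau\}$. For large $\tau_0$, [C0]--[C1] follow from [A2]--[A3], because
$\ve R^2\geq4mk$. Eventually $r=3K\sqrt\tau$. Since $\eta$ is arbitrary, the output for $|y|\geq R$ and
[A3] for $|y|\leq R$ give the first part of \eqref{profile}. In particular, $|v-\rho|\ls\jy^2/\tau$.

Now dilate $\cM$ by the fixed factor $e^{\tau/2}$. On backward parabolic neighborhoods of unit size, its radius solves
\eqref{u-eq}, is bounded below, and is bounded in $C^2$, hence in every $C^j$. Its difference from the radius of the
shrinking cylinder thus solves a uniformly parabolic linear equation with smooth bounded coefficients.
Schauder estimates give $|\nabla^j(v-\rho)|\ls\jy^2/\tau$. Interpolation applied to $v-\sqrt U$ gives the rest
of \eqref{profile}.
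\end{proof}

\begin{proof}[Proof of Corollary~\ref{Global}]
Corollary~\ref{Tame} covers the rescaled box $Q_{\sqrt\tau}$. A point $X=(x,z)\in\cM_t$ outside this box has
$s:=\max\{|x|,|z|\}$ with $t_s<t$. At time $t_s$, the rescaled position of $X$ lies on $\partial Q_{\sqrt\tau}$.
Comparison with spheres puts $X$ within $C|t_s|^{1/2}$ of $\cM_{t_s}$. By Corollary~\ref{Tame}, therefore,
$|z|\ls|t_s|^{1/2}$ and $s=|x|$.

For any $x$ with $|x|=s$, translate $\cM_{t_s}$ by $-(x,0)$ and dilate by $|t_s|^{-1/2}$. By \eqref{profile}, the
result converges smoothly to $\{|z|^2=3m\}$ as $s\to0$. Lemma~\ref{Persist}, with $T=\frac54$, shows that the flow near $(x,0)$ remains
a nearly cylindrical graph, with $u^2=m|t_s|-2mt+o(|t_s|)$. This is \eqref{global}. The argument applies for
$t<0$, and under [A4] for $t\leq|t_s|/4$.
\end{proof}

\section{Improved estimates for the inner region}\label{Inner}

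Let $w$ be as in [D1]--[D3], and put $\xi=\chi w$. Fix an eigenvalue $\mu\leq0$ of $L$, and let $\mu_+$ be the next
larger one. Write $\xi=\xi_++\xi_0+\xi_-$ for the components with eigenvalues $>\mu$, $=\mu$, and $<\mu$.
Let $B$ act on $\cH_{j,l}$ by $\beta_{j,l}$, and set
\[
 \epsilon(\tau)=\tau^{-9/10}+\big(\tau\|\chi(v-v_*)\|+\tau\|\chi(\tilde v-v_*)\|\big)^{9/10}.
\]
Let $g=e^{-K^2\tau/40}$ in cases [D1]--[D2], and $g=\tau^{-19/5}$ in case [D3].

\begin{lemma}\label{Modes}
Given $K$ and $\mu$, there is $\eta>0$ such that at any time $\tau\geq\tau_*$ at which $v$ and $\tilde v$ are
$(K,\eta)$-tame,
\begin{align}
 \Dt\|\xi_+\|&\geq\mu_+\|\xi_+\|-C\tau^{-1}\|\xi\|-Cg,\label{plus}\\
 \Dt\|\xi_-\|&\leq(\mu-\kappa)\|\xi_-\|+C\tau^{-1}\|\xi\|+Cg,\label{minus}\\
 \big\|\dt\xi_0-(\mu+\tau^{-1}B)\xi_0\big\|&\leq G:=C\tau^{-1}\big(\|\xi_+\|+\|\xi_-\|+\epsilon\|\xi\|\big)+Cg.\label{zero}
\end{align}
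The constants $C$ and $\tau_*$ depend on $v,\tilde v$ only through their tameness constants.
\end{lemma}

Derivatives of norms are taken in the Dini sense. The lemma is proved in Appendix~\ref{AppModes}.

\subsection{The invariant}
\begin{theorem}\label{Invariant}
If $v$ satisfies [A1]--[A3], there is $\psi\in\cH_{2,0}$ such that
$\|\chi(v-v_*)-\tau^{-2}\psi\|\ls\tau^{-27/10}$ for each $K$. Hence
$v=v_*+\tau^{-2}\psi+\cO(\tau^{-5/2})$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{Modes} with $\mu=0$ to $w=v-v_*$. By \eqref{profile}, $\|\xi\|=o(1/\tau)$, so $\epsilon\to0$.
Write $\xi_0=a_1+a_2$, with $a_1\in\cH_{1,1}$ and $a_2\in\cH_{2,0}$. Then \eqref{zero} gives
\begin{equation}\label{a12}
 \|a_1(\tau)\|\leq\int_\tau^\infty G,\qquad\|\dt(\tau^2a_2)\|\leq\tau^2G.
\end{equation}
For large $T>\tau_0$, let $\vartheta=\tau\min\{\tau,T\}^{9/10}$ and $S=\sup_{\tau\geq\tau_0}\vartheta\|\xi\|<\infty$.
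Below, $C$ is independent of $\tau_0$ and $T$, and $C'$ is independent of $T$. Integrating \eqref{plus} back from
infinity and \eqref{minus} forward from $\tau_0$ yields
\[
 \|\xi_\pm\|\leq\frac{CS}{\tau\vartheta}+C'\tau^{-3},\qquad\text{so}\qquad
 G\leq\frac{C\epsilon_0S}{\tau\vartheta}+C'\tau^{-19/5},
\]
where $\epsilon_0=\sup_{\tau\geq\tau_0}\epsilon\geq\tau_0^{-1}$. Both $\vartheta/\tau$ and $\tau^{19/10}/\vartheta$ are
nondecreasing. Hence
\[
 \int_\tau^\infty\frac{d\sigma}{\sigma\vartheta(\sigma)}\leq\frac1{\vartheta(\tau)},\qquad
 \int_{\tau_0}^\tau\frac{\sigma\,d\sigma}{\vartheta(\sigma)}\leq\frac{10\tau^2}{\vartheta(\tau)}.
\]
With \eqref{a12}, these give $S\leq C\epsilon_0S+C'$. Fix $\tau_0$ with $C\epsilon_0\leq\frac12$, and let
$T\to\infty$. We obtain $\|\xi\|\ls\tau^{-19/10}$.

It follows that $\epsilon\ls\tau^{-4/5}$, $\|\xi_\pm\|\ls\tau^{-29/10}$, and $G\ls\tau^{-37/10}$. By \eqref{a12},
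$a_1=\cO(\tau^{-27/10})$ and $\tau^2a_2=\psi+\cO(\tau^{-7/10})$ for some $\psi$. The local $C^j$ estimates follow by
interpolation, since all derivatives of $w$ are bounded.
\end{proof}

In particular, $\epsilon\ls\tau^{-4/5}$ whenever both flows satisfy [A1]--[A3].

\subsection{The exponential rates}
\begin{theorem}\label{Dichotomy}
Let $w$ be as in [D1] or [D2], for flows satisfying [A1]--[A3]. Either $w=\cO(e^{-N\tau})$ for all $N$, or
$w=\tau^\beta e^{\mu\tau}\{\psi+o(1)\}$ for an admissible $(\mu,\beta,\psi)$. If $w=o(\tau^{-2})$, then
\begin{equation}\label{inner}
 w=e^{-\gamma\tau}\{\psi+\cO(\tau^{-4/5})\}
\end{equation}
for some $\psi\in E(-\gamma,0)$, possibly zero.
\end{theorem}

\begin{proof}
We descend through the spectrum, using a version of the Merle--Zaag lemma \cite{MZ} at each step. Fix $N\geq1$ and
$K$ with $K^2/40>N+2$. Let $\mu\in[-N,0]$ be an eigenvalue for which
\begin{equation}\label{descent}
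 \|\xi\|\ls e^{(\mu_+-\kappa/2)\tau}.
\end{equation}
This holds for $\mu=0$. Put $p=\|\xi_+\|$, $a=\|\xi_0\|$, and $s=\|\xi_-\|+e^{-(N+1)\tau}$. For large $\tau$, we have
$g\leq s/\tau$. So with $J=C(p+a+s)/\tau$, Lemma~\ref{Modes} gives
\[
 p'\geq\mu_+p-J,\qquad|a'-\mu a|\leq J,\qquad s'\leq(\mu-\kappa)s+J.
\]
The ratio $q=p/(a+s)$ satisfies $q'\geq2\kappa q-C/\tau$ where $q\leq1$. So for $C_1$ large, the inequality
$q\geq C_1/\tau$ persists if it holds at one late time. In that event $p>0$ and $p'\geq(\mu_+-\kappa/4)p$,
contradicting \eqref{descent}. Thus $p\ls(a+s)/\tau$. There are now two cases.

If $a\leq s$ for all large $\tau$, then eventually $s'\leq(\mu-\kappa/2)s$. So $\|\xi\|\ls e^{(\mu-\kappa/2)\tau}$,
which is \eqref{descent} for the next lower eigenvalue, and the descent continues.

Otherwise, $q=s/a$ is less than $1$ at arbitrarily late times, and $q'\leq-\kappa q+C/\tau$ where $q\leq1$.
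Hence $p+s\ls a/\tau$, and the descent stops. By \eqref{zero}, the nonzero vector $Y=e^{-\mu\tau}\xi_0$ satisfies
\begin{equation}\label{Y}
 \frac{dY}{d\log\tau}=BY+\cO(\tau^{-4/5})\|Y\|.
\end{equation}
This can be written as a linear system whose matrix is the constant diagonal matrix $B$ plus a term integrable in
$\log\tau$. By Levinson's theorem \cite[Theorem~1.3.1]{Ea}, such a system has a basis of solutions
$\tau^{\beta_i}\{\psi_i+o(1)\}$, where $\psi_i$ is an eigenbasis of $B$ with eigenvalues $\beta_i$. Therefore
$\|\xi-\tau^\beta e^{\mu\tau}\psi\|=o(\tau^\beta e^{\mu\tau})$ for some $0\neq\psi\in E(\mu,\beta)$. For bounded $y$, the function
$w-\tau^\beta e^{\mu\tau}\psi$ solves \eqref{w-eq} up to a source $\cO(\tau^{\beta-1}e^{\mu\tau})$. So interior
estimates convert the $L^2$ bound into local $C^j$ bounds. If $\mu=0$, then $\beta=-2$, because
$w=\cO(\tau^{-2})$ by Theorem~\ref{Invariant}.

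If the descent passes all of $[-N,0]$, then $w=\cO(e^{-(N-1)\tau})$. As $N$ is arbitrary, the dichotomy follows.

Finally, if $w=o(\tau^{-2})$, the descent passes $0$ and reaches the next eigenvalue, $-\gamma$. If it passes
$-\gamma$ too, then \eqref{inner} holds with $\psi=0$. If it stops there, the eigenvalues of $B$ in \eqref{Y} belong
to $\{0,-3\}$. So $Y$ is bounded, and integrating \eqref{Y} gives $Y=\psi+\cO(\tau^{-4/5})$ with $B\psi=0$.
Interior estimates again give \eqref{inner}.
\end{proof}

\section{Improved estimates for the outer region}\label{Outer}

\subsection{Up to the singular time}
\begin{theorem}\label{UpTo}
Let $w$ be as in Theorem~\ref{Dichotomy}, with $w=o(\tau^{-2})$, and set $W=e^{-\tau/2}w$. Then for all small $x$, all small
$t<0$, and all $i,j\geq0$,
\[
 u^i\,|\nabla_x^i\nabla_\omega^jW|\ls(|x|^2+|t|)^{\frac12+\gamma}.
\]
\end{theorem}

\begin{proof}
We work in the region $\{\tau\geq\tau_0,\ R\leq|y|\leq\delta e^{\tau/2}\}$, where \eqref{w-eq} holds by
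Corollary~\ref{Global}. Here $o(1)$ denotes quantities that are uniformly small when $\delta$ is small and $\tau_0$ is large.
Define
\[
 s=\frac{|y|^2}{2\tau},\qquad\Phi=e^{-\gamma\tau}|y|^{1+2\gamma}\Big(\frac s{1+s}\Big)^{3/4}.
\]
The operator $\dt+\frac12y\cdot\nabla-\frac12$ annihilates $e^{-\gamma\tau}|y|^{1+2\gamma}$, and
$(\dt+\frac12y\cdot\nabla)s=(1-\tau^{-1})s$. Hence
\[
 \big(\dt+\tfrac12y\cdot\nabla-\tfrac12\big)\Phi=\tfrac34(1-\tau^{-1})\frac\Phi{1+s}.
\]
By \eqref{global}, $\tilde v/v=1+o(1)$ and $v^2\geq\{1-o(1)\}2m(1+s)$. Also by \eqref{global}, on functions of $y$ alone, $\cP$ has bounded
second-order coefficients, first-order coefficients $o(1)/v$, and zeroth-order coefficient
$\{m+o(1)\}/v^2$. Since $|\nabla^j\Phi|\ls|y|^{-j}\Phi$, we get
\[
 \cP\Phi\leq\Big(\frac C{|y|^2}+\frac{m+o(1)}{v^2}\Big)\Phi
 \leq\Big(\frac C{R^2}+\frac C\tau+\frac12+o(1)\Big)\frac\Phi{1+s}.
\]
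Thus for suitable $R,\delta,\tau_0$,
\begin{equation}\label{barrier}
 (\dt-\cL)\Phi\geq\frac\Phi{8(1+s)}.
\end{equation}

Take $\psi$ from \eqref{inner}, and set $\zeta=w-\chi_0(|y|/\sqrt\tau)e^{-\gamma\tau}\psi$. Then
$(\dt-L)(e^{-\gamma\tau}\psi)=0$, and $\psi$ has degree at most $1+2\gamma$ in $y$. By tameness, the coefficients
of $\cL-L$ are $\cO(s)$ for $R\leq|y|\leq\sqrt\tau$. Derivatives of the cutoff are supported where
$\frac18\leq s\leq\frac12$. Therefore
\[
 |(\dt-\cL)\zeta|\ls s\,e^{-\gamma\tau}|y|^{1+2\gamma}\,\mathbf 1_{\{s\leq1/2\}}\ls\frac\Phi{1+s}.
\]
On $|y|=R$, \eqref{inner} gives $|\zeta|\ls\tau^{-4/5}e^{-\gamma\tau}\ls\Phi$. On $|y|=\delta e^{\tau/2}$, we have
$|\zeta|\ls e^{\tau/2}\ls\Phi$. At $\tau=\tau_0$, we have $|\zeta|\ls\Phi$ by compactness. By \eqref{barrier} and the
maximum principle, $|\zeta|\ls\Phi$ throughout. Hence $|w|\ls e^{-\gamma\tau}\jy^{1+2\gamma}$ for
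$|y|\leq\delta e^{\tau/2}$, which is the case $i=j=0$.

On a backward parabolic neighborhood of $(x,t)$ of size $c\,u(x,\omega,t)$, \eqref{global} shows that $u$ varies
by a bounded factor and that $|x|^2+|t|$ grows by at most a bounded factor. Interior estimates at that scale give the
derivative bounds.
\end{proof}

\subsection{Through the singular time}
\begin{theorem}\label{Through}
If $\cM$ and $\tilde\cM$ satisfy [A1]--[A4] and \eqref{universal}, then \eqref{arrival} holds.
\end{theorem}

\begin{proof}
\textsc{Step 1.} For $x_0\in\bR^k$, let $\vp=|z|^2-\frac m{2k}|x-x_0|^2+mt$. Along any smooth flow,
$(\partial_t-\Delta)\vp\leq m-2m+m=0$. Fix a small $\delta$, and let $|x_0|\leq\delta/2$. By \eqref{global},
$\vp<0$ on $\cM_t\cap\partial Q_\delta$ for small $t\geq0$. On $\cM_0\cap Q_\delta$, we have $\vp\leq0$ where
$|x|\geq2|x_0|$, and $\vp\leq C|x_0|^2/|\log|x_0||$ everywhere. Apply the maximum principle and evaluate at $x=x_0$.
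For small $t\geq0$, this gives
\begin{equation}\label{after}
 |z|^2+mt\ls\frac{|x|^2}{|\log|x||}\qquad\text{on }\cM_t\cap Q_{\delta/2},
\end{equation}
with right side zero at $x=0$. The same holds for $\tilde\cM$. In particular, neither flow contains the origin at a
small time $t\neq0$.

\textsc{Step 2.} For small $r$, set $t_-=-r^2/(4m)$ and $t_+=\theta r^2/|\log r|$, where $\theta\leq\frac1{40}$.
We claim that if $\theta$ is small, then $W=\tilde u-u$ satisfies
\begin{equation}\label{lateral}
 |W|\ls r^{1+2\gamma}\qquad(|x|=r,\ t_-\leq t\leq t_+).
\end{equation}
For $t\leq0$, this is \eqref{universal}. For $0\leq t\leq t_+$ and $\big||x|-r\big|\leq r/2$, Corollary~\ref{Global} shows that
both flows are graphs with radii comparable to $1/q_1$, where $q_1=|\log r|^{1/2}/r$. So $\partial_tW=\cP W$ there, where
$\cP$ is now formed from $u,\tilde u$, and
$|\cP f|\leq C(|\nabla^2f|+q_1|\nabla f|+q_1^2|f|)$ for functions $f$ of $x$. Put $q_2=4|\log r|/r$. For large $C_1,C_2$,
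independent of $r$ and $\theta$, the function
\[
 C_1r^{1+2\gamma}e^{C_2q_1^2t}+r\,e^{C_2q_2^2t}\,\frac{\cosh\big(q_2(|x|-r)\big)}{\cosh(2|\log r|)}
\]
is a supersolution that dominates $|W|$ on the parabolic boundary. If $16C_2\theta\leq1$, its second term is at most
$2r^2$ on $|x|=r$. This proves \eqref{lateral}.

\textsc{Step 3.} Let $t,t'\in[t_-,t_+]$ with $s:=t-t'>C_3r^{2+2\gamma}$. We compare $\tilde\cM_\sigma$ with
$\cM_{\sigma+s}$ in $Q_r$, for $t_-\leq\sigma\leq t'$. By Corollary~\ref{Global}, the flows meet $\partial Q_r$ only in graphs
over $|x|=r$. On these graphs, and in all of $Q_r$ at negative times, we have $u<r$ and
$\partial_tu=-\{m+o(1)\}/u\leq-1/(2r)$. So if $C_3$ is large, \eqref{lateral} gives
$u(\sigma+s)<\tilde u(\sigma)$ on $|x|=r$.

At $\sigma=t_-$, the hypersurfaces are disjoint in $Q_r$. This follows in the same way from \eqref{universal} if
$t_-+s<0$. Otherwise it follows from \eqref{after}, because $\tilde u^2(t_-)\geq r^2/3$. A first contact would thus be
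interior. By Step~1, it would occur at a regular point of both flows, contrary to the strong maximum principle. Hence
$\cM_t\cap\tilde\cM_{t'}\cap Q_r=\emptyset$. The roles of the flows may be exchanged.

Finally, let $0\neq X\in\cM_t\cap\tilde\cM_{t'}$. By \eqref{global} and \eqref{after}, both $t$ and $t'$ lie in
$[t_-,t_+]$ for $r=C_4|X|$, with $C_4$ large. So $|t-t'|\leq C_3r^{2+2\gamma}$. If $X=0$, then $t=t'=0$.
\end{proof}

\section{The second bootstrap machine}\label{Second}

We now prescribe asymptotics by the finite-dimensional shooting method used in \cite{BK,AV,NZ,CDS}.
Call a flow of closed embedded hypersurfaces \emph{simple} if it satisfies [A1]--[A3] and, away from the origin,
converges smoothly with multiplicity one to an embedded hypersurface as $t\nearrow0$.

\subsection{Inputs}
The machine accepts either of the following:
\begin{itemize}
\item[{[Ia]}] $v=v_*$, $(\mu,\beta)=(0,-2)$, and any $\psi\in\cH_{2,0}$;
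\item[{[Ib]}] the rescaled radius $v$ of a simple flow, and an admissible $(\mu,\beta,\psi)$ with $\mu<0$.
\end{itemize}

\subsection{Outputs}
\begin{theorem}\label{Realize}
In either case, there is a simple flow with $\tilde v-v=\tau^\beta e^{\mu\tau}\{\psi+o(1)\}$.
\end{theorem}

\subsection{Structure}
\begin{proof}[Proof of Theorem~\ref{Realize}]
Put $\varpi=\tau^\beta e^{\mu\tau}$. Fix $K\gg D_0^2$ with $K^2/40>|\mu|+1$. Then fix $\eta\ll D_0^{-2}$ as in
Lemma~\ref{Modes}. Take $\ve,R$ from Theorem~\ref{Radius} for $(3K,\eta)$, and let $r=3K\sqrt\tau$. The large time
$\tau_0$ is chosen last. No constant below depends on $\tau_0$ or on the shooting parameter.

\textsc{Initial data.} Let $E^u$ be the finite-dimensional sum of those $\cH_{j,l}$ with $\mu_{j,l}>\mu$, or with
$\mu_{j,l}=\mu$ and $\beta_{j,l}\geq\beta$. Let $\Pi$ be the orthogonal projection onto it. At time $\tau_0$, the map
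$\vp\mapsto\Pi(\chi^2\vp)$ of $E^u$ is exponentially close to the identity. So for each $d_0\in E^u$ with
$\|d_0\|\leq\tau_0^{-1/4}$, there is a unique $\vp\in E^u$ with $\Pi(\chi^2\vp)=\psi+d_0$. Set
\[
 \tilde v(\tau_0)=v(\tau_0)+\varpi(\tau_0)\chi\vp.
\]
The added term and its derivatives are $\cO(\tau_0^{-2}\jy^2)$. In case [Ia], this is because $\vp$ has degree at most
two. Since $v$ satisfies \eqref{profile} in both cases, [C0] holds, and $\tilde v(\tau_0)$ is tame with uniform
constants.

We complete this graph to a closed hypersurface $\tilde\cN_{\tau_0}$ that is flat at every point outside
$Q_{K\sqrt{\tau_0}}$. In case [Ia], continue the graph to $|y|=7K\sqrt{\tau_0}$ and add an
$O(k)\times O(m+1)$-invariant rounded cap of curvature $\cO(1/K)$. In case [Ib], keep the rest of $\cN_{\tau_0}$.
Flatness holds because the graph is nearly cylindrical, of radius at least $K/2$, for $|y|\geq K\sqrt{\tau_0}-D_0$.
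In case [Ib], we use Corollary~\ref{Global} for this near the origin, and simplicity away from the origin.

\textsc{Bootstrap.} Evolve $\tilde\cN_{\tau_0}$, and put $\xi=\chi(\tilde v-v)$ and $d=\varpi^{-1}\Pi\xi-\psi$.
Then $d(\tau_0)=d_0$, while $\varpi^{-1}\|(1-\Pi)\xi\|$ is exponentially small at $\tau_0$. Let $\tau_1\geq\tau_0$ be the
supremum of the times up to which the flow is smooth, [C1] holds, and
\begin{equation}\label{boot}
 \|\xi\|\leq(\|\psi\|+1)\varpi,\qquad\|d\|\leq\tau^{-1/4}.
\end{equation}
Theorem~\ref{Radius} applies up to $\tau_1$. The Schauder argument of Corollary~\ref{Tame}, now using the initial
bounds, shows that $\tilde v$ is $(K,\eta)$-tame with uniform constants.

The flow cannot become singular at a finite $\tau_1$. Indeed, tameness bounds the curvature in $Q_{2K\sqrt\tau}$.
Consider a point $X$ whose rescaled position $e^{\tau/2}X$ lies outside $Q_{K\sqrt\tau}$ at some time before $\tau_1$.
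Either it did so initially, or it crossed $\partial Q_{K\sqrt\tau}$. In both cases, the rescaled flow was flat at that point
at that moment. Lemma~\ref{Pseudo} then controls the flow near $X$ for as long as it exists, up to $t=0$. If $\tau_1=\infty$,
this applies to every $X\neq0$, and gives the smooth convergence required of a simple flow.

By \eqref{boot}, $\|\xi\|\ls\tau^{-2}$. Interpolation gives $|\tilde v-v|\ls\tau^{-3/2}$ for $|y|\leq R$. Since
$\ve R^2\geq4mk$, Condition~[C1] holds with room to spare. Using Theorem~\ref{Invariant} in case [Ib], we also have
$\epsilon\ls\tau^{-4/5}$ and $g\ls\tau^{-9/5}\varpi$. So \eqref{minus} gives
\begin{equation}\label{stable1}
 \|\xi_-\|\ls\varpi/\tau.
\end{equation}
Let $f=\varpi^{-1}\|(1-\Pi)\xi_0\|$. All $\beta_{j,l}$ lie in $\mathbb Z/m$, and $\|\xi_+\|\leq\tau^{-1/4}\varpi$. So
\eqref{zero} gives
\begin{equation}\label{stable2}
 f'\leq-f/(m\tau)+C\tau^{-5/4},
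\end{equation}
whence $f\ls\tau_0^{-1/4}$. Thus the first inequality of \eqref{boot} also holds with room to spare. Consequently, if
$\tau_1<\infty$, then $\|d(\tau_1)\|=\tau_1^{-1/4}$.

\textsc{Shooting.} Put $d_+=\xi_+/\varpi$. We have $(B-\beta)\psi=0$, and $B-\beta\geq0$ on the part of $E^u$ with
eigenvalue $\mu$. So \eqref{plus}, \eqref{zero}, and \eqref{stable1} imply
\[
 \tfrac12\dt\|d\|^2\geq\kappa\|d_+\|^2-C\tau^{-1}\|d_+\|-C\tau^{-9/5}\|d\|\geq-C\tau^{-2}.
\]
At any time $\tau\leq\tau_1$ at which $\|d\|=\tau^{-1/4}$, it follows that
\[
 \dt\big(\tau^{1/2}\|d\|^2\big)\geq\tfrac12\tau^{-1}-C\tau^{-3/2}>0.
\]
Suppose $\tau_1$ were finite for every $d_0$. By this transversality and smooth dependence on initial data, $\tau_1$ would
be continuous in $d_0$, and equal to $\tau_0$ when $\|d_0\|=\tau_0^{-1/4}$. Then
$\tau_0^{1/4}d_0\mapsto\tau_1^{1/4}d(\tau_1)$ would retract the unit ball of $E^u$ onto its boundary, which is impossible.

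So $\tau_1=\infty$ for some $d_0$. For this choice, \eqref{boot}--\eqref{stable2} give
$\|\xi-\varpi\psi\|=o(\varpi)$. Interior estimates for \eqref{w-eq} give the same bound locally in each $C^j$. In
particular, $\tilde v$ satisfies [A2]--[A3], and the flow is simple.
\end{proof}

\section{Proof of the Main Theorem}\label{Finish}

\begin{proof}[Proof of the Main Theorem]
Take $\psi$ from Theorem~\ref{Invariant}, and define $\Lambda$ by
$2\rho\psi=m\{\Lambda(y,y)-2\tr\Lambda\}$. Squaring the expansion of $v$ gives the formula in Part~\textsc{(i)}. Dilation by
$\lambda$ replaces $v(\cdot,\tau)$ by $v(\cdot,\tau+2\log\lambda)$. This changes $v^2$ by
$-2m(\log\lambda)h\tau^{-2}+\cO(\tau^{-5/2})$, which proves the transformation law.

If $\Lambda(\cM)=\Lambda(\tilde\cM)$, then $\tilde v-v=o(\tau^{-2})$, and Theorems~\ref{UpTo} and \ref{Through} give
\eqref{universal} and \eqref{arrival}. Conversely, \eqref{universal} implies $\tilde v-v=\cO(e^{-\gamma\tau})$ for bounded $y$, so
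the invariants agree. If $k=1$, then $\Lambda$ is a number, and the transformation law determines $\lambda$. This proves
Part~\textsc{(ii)}.

Let $\Omega_a$ be the standard rotation fields of $\bS^m$. They span each tangent space, and
$\sum\Omega_a^2=\Delta_\omega$. By Part~\textsc{(i)}, $\Omega_av=o(\tau^{-2})$, so Theorems~\ref{Dichotomy} and \ref{UpTo} apply to
each $\Omega_av$. Apply $\Omega_a$ to \eqref{inner}, sum over $a$, and invert $\Delta_\omega$ on functions of mean zero.
These operations preserve $E(-\gamma,0)$, so we obtain the expansion of $v-\bar v$. Theorem~\ref{UpTo} gives
\eqref{round} for $j\geq1$, and integration along $\bS^m$ gives it for $j=0$. This proves Part~\textsc{(iii)}.

Part~\textsc{(iv)} is contained in Theorem~\ref{Dichotomy}.

Theorem~\ref{Realize} with input [Ia] realizes every $\Lambda$, hence every admissible triple with $\mu=0$. With input [Ib],
it realizes every admissible triple with $\mu<0$. Taking $(\mu,\beta)=(-\gamma,0)$ changes $\psi_\cM$ to $\psi_\cM+\psi$
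and leaves $\Lambda$ fixed. So every pair $(\Lambda,\psi_\cM)$ occurs, and \eqref{round} is optimal. For the two flows just
described, fix $(y,\omega)$ with $\psi(y,\omega)\neq0$. There $|\tilde u-u|$ is comparable to $|t|^{1/2+\gamma}$, $|X|$ to
$|t|^{1/2}$, and $|\partial_t\tilde u|$ to $|t|^{-1/2}$. Hence \eqref{universal} and \eqref{arrival} are optimal; these closed flows
have continuations satisfying [A4] by Theorem~B. This proves Part~\textsc{(v)}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{Formal}}\label{AppFormal}

Put $V=2m(1+f)$ in \eqref{V-eq}. While $1+f\geq\frac12$ and $f$ is bounded in $C^2$, the equation reads
\[
 \dt f=Lf-\tfrac12|\nabla f|^2+\tfrac12f|\nabla f|^2-\tfrac m2\nabla^2f(\nabla f,\nabla f)+\cdots,
\]
where the omitted term is a smooth function of $(f,\nabla f,\nabla^2f)$ vanishing to fourth order. With $c=4+k-m$,
differentiation gives $b'=-b^2+cb^3+\cO(\tau^{-4}\log^2\tau)$. Substitute $f=\frac12bh+kb^2+b^3f_3$, using $Lh=0$ and $L1=1$.
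The terms of order $b^2$ cancel, since $-\frac12h=k-\frac12|y|^2$. Those of order $b^3$ cancel if
\[
 Lf_3=\tfrac c2h-2k-\tfrac14h|y|^2+\tfrac m2|y|^2.
\]
The kernel of $L$ on radial polynomials is spanned by $h$. The component of $h|y|^2$ along $h$ is $(8+2k)h$, by
\eqref{ladder} below. So the component of the right side is $(\frac c2-2-\frac k2+\frac m2)h=0$, and a solution $f_3$,
quadratic in $|y|^2$, exists. All remaining terms, and their derivatives, are bounded by $\tau^{-4}\log^2\tau$ times powers of $\jy$.

For $|y|\leq2K\sqrt\tau$, the function $v_*^2-U+2mk/\tau$ and its derivatives are $\cO(\tau^{-2}\jy^2\log\tau)$. So $v_*$ is tame
and satisfies \eqref{profile}.\qed

\section{Proof of Lemma~\ref{Modes}}\label{AppModes}

Extend $\cL$ to all $y$ by setting $\hat\cL=L+\chi_0(|y|/(2K\sqrt\tau))(\cL-L)$. The function
$\dt\xi-\hat\cL\xi$ consists of cutoff terms, together with $\chi\cR$ in case [D3]. The cutoff terms are polynomially
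bounded and supported in $|y|\geq K\sqrt\tau/2$. Hence
\begin{equation}\label{xi-eq}
 \|\dt\xi-\hat\cL\xi\|\ls g.
\end{equation}

\subsection{Testing against eigenfunctions}
The coefficients of $\cL-L$ are smooth functions of the $2$-jets of $v$ and $\tilde v$ that vanish when $v=\tilde v=\rho$.
By tameness, they and their derivatives are $\cO(\jy^2/\tau)$. So for each eigenfunction $\vp$ of $L$,
\begin{equation}\label{test1}
 \|(\hat\cL-L)\vp\|+\|(\hat\cL-L)^*\vp\|\ls\tau^{-1},
\end{equation}
where $*$ denotes the formal Gaussian adjoint.

Since $v_*$ is independent of $\omega$, \eqref{u-eq} shows that $F'(v_*)=\Delta_y+v_*^{-2}(\Delta_\omega+m)$, up to coefficients
$\cO(\jy^4\tau^{-2})$. Thus when $v=\tilde v=v_*$, we have
\[
 \cL=L+\tau^{-1}\mathcal B,\qquad\mathcal B:=-\frac h{4m}(\Delta_\omega+m),
\]
up to coefficients that, with their derivatives, are $\cO(\jy^4\tau^{-2}\log\tau)$.

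For general $v$, the function $f=\tau\chi(v-v_*)$ satisfies $|\nabla^jf|\ls\jy^2$ for all $j$. Interpolation in Gaussian
Sobolev spaces and H\"older's inequality give $\|\jy^N\nabla^jf\|\ls\|f\|^{9/10}$ for all $N,j$. The same applies to
$\tilde v$, and the region $|y|\geq K\sqrt\tau/2$ contributes exponentially little. Therefore
\begin{equation}\label{test2}
 \|(\hat\cL-L-\tau^{-1}\mathcal B)^*\vp\|\ls\epsilon/\tau.
\end{equation}

Write $y_i=A_i+2\partial_i$. The operator $A_i=y_i-2\partial_i$ raises Hermite degree by one, and $\partial_i$ lowers it by one.
On degree $j$, the degree-preserving part of multiplication by $|y|^2$ is thus
\begin{equation}\label{ladder}
 2\sum_i(A_i\partial_i+\partial_iA_i)=4(y\cdot\nabla_y-2\Delta_y)+2k=4j+2k.
\end{equation}
The symmetric operator $\mathcal B$ preserves $l$, and within an eigenspace of $L$, $l$ determines $j$. By \eqref{ladder}, the
compression of $\mathcal B$ to that eigenspace is $B$. Now \eqref{plus} follows from \eqref{xi-eq} and \eqref{test1}, and
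\eqref{zero} follows from \eqref{xi-eq} and \eqref{test2}.

\subsection{The spectral gap}
The coefficient of $\Delta_\omega$ in $\hat\cL-L$ is not small when $|y|\sim\sqrt\tau$. So we use compactness to show that
\begin{equation}\label{gap}
 \langle\hat\cL\xi_-,\xi_-\rangle\leq(\mu-\kappa)\|\xi_-\|^2
\end{equation}
for $\eta$ small and $\tau$ large.

Let $\mathsf a$ be the principal coefficient of $\hat\cL$ and $\mathsf c$ its zeroth-order coefficient. The first two
tameness inequalities give $C_K^{-1}\leq\mathsf a\leq C_K$ and $|\mathsf c|\leq C_K$. They also bound the following by $C_K\eta$:
the first-order coefficients of $\hat\cL-L$, its second-order coefficients having a $y$-index, and the divergence of
$\mathsf a$. Integrating by parts and using $\|\jy f\|\ls\|f\|_{H^1}$, we get
\[
 \langle\hat\cL f,f\rangle\leq-\langle\mathsf a\nabla f,\nabla f\rangle+\langle\mathsf cf,f\rangle+C_K\eta\|f\|_{H^1}^2.
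\]
Here $C_K$ does not depend on the constants $C_j$.

Suppose \eqref{gap} fails at times $\tau_i\to\infty$, for pairs $v_i,\tilde v_i$ with common tameness constants. Let $f_i$ be the
corresponding functions $\xi_-/\|\xi_-\|$. If $\eta$ is small in terms of $K$, then $\|f_i\|_{H^1}\leq C(K,\mu)$. A subsequence
converges weakly in $H^1$ and strongly in $L^2$ to a unit vector $f$, in the spectral subspace where $L\leq\mu-2\kappa$.
The coefficients $\mathsf a$ and $\mathsf c$ converge locally uniformly to those of $L$. By lower semicontinuity,
\[
 \mu-\kappa\leq\langle Lf,f\rangle+C(K,\mu)\eta\leq\mu-2\kappa+C(K,\mu)\eta,
\]
where $\langle Lf,f\rangle$ denotes the quadratic form. This is false if $\eta$ is small in terms of $K$ and $\mu$, which proves
\eqref{gap}.

Finally,
\[
 \tfrac12\Dt\|\xi_-\|^2=\langle\hat\cL\xi_-,\xi_-\rangle+\langle(\hat\cL-L)(\xi_++\xi_0),\xi_-\rangle
 +\langle\dt\xi-\hat\cL\xi,\xi_-\rangle.
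\]
So \eqref{gap}, \eqref{test1}, and \eqref{xi-eq} give \eqref{minus}.\qed

\end{document}
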